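\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\h}{\hookrightarrow}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Well-posedness for barotropic viscous fluids\\ with bounded density and critical momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the compressible barotropic Navier--Stokes system in dimension $N\geq2$, for an arbitrary locally Lipschitz pressure law. We prove that weak solutions with $\rho,1/\rho\in L^\infty$ and $u\in L^2_t(L^\infty_x)$ are unique. For initial momenta in a critical class containing all the spaces $B^{N/q-1}_{q,2}$, $q<\infty$, such a solution exists locally in time if and only if $\D^{-1}\dv m_0$, with its low frequencies removed, is bounded. No smallness and no regularity of the density are required. It follows that the system is uniquely solvable for all data in $B^{N/p}_{p,1}\times B^{N/p_1-1}_{p_1,1}$, $p_1<\infty$, exactly when $\frac1p+\frac1{p_1}>\frac1N$.
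\end{abstract}

\section{Introduction}

We consider the Cauchy problem for a viscous barotropic fluid:
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\A u+\n P(\rho)=0,\\
(\rho,\rho u)_{|t=0}=(\rho_0,m_0).
\end{cases}
\end{equation}
The unknowns are the density $\rho>0$ and the velocity $u$, and $x\in\R^N$ with $N\geq2$. The viscosity operator is $\A=\mu\D+(\lambda+\mu)\n\dv$, with constants $\mu>0$ and $\nu:=\lambda+2\mu>0$. The pressure $P$ is any locally Lipschitz function on $(0,\infty)$. We impose no decay at infinity, so periodic flows are included.

Local well-posedness for smooth data goes back to J.~Nash \cite{Nash}, and global weak solutions were constructed by P.-L.~Lions \cite{Lions}. Up to a change of the pressure law, \eqref{NS} is invariant under
\begin{equation}\label{scaling}
(\rho,u)(t,x)\longrightarrow(\rho,\,ru)(r^2t,rx),\qquad r>0.
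\end{equation}
R.~Danchin \cite{D1,D2} solved the system in Besov spaces which are critical for \eqref{scaling}. B.~Haspot \cite{H1} then decoupled the two Lebesgue indices, taking
\begin{equation}\label{besov}
\rho_0-1\in B^{\frac Np}_{p,1},\qquad \inf\rho_0>0,\qquad u_0\in B^{\frac N{p_1}-1}_{p_1,1}.
\end{equation}
For $p_1\leq p<2N$ and $\frac1{p_1}\leq\frac1N+\frac1p$, he obtained existence if $\frac1p+\frac1{p_1}>\frac1N$, and uniqueness if $\frac1p+\frac1{p_1}\geq\frac2N$. In \cite{H2} he allowed all finite $p$, with the same gap between existence and uniqueness. On the diagonal $p=p_1$, the gap was closed by Danchin \cite{D3} for $p<2N$, and the solution map is continuous \cite{GYZ}. Continuity fails for $p=p_1\geq2N$ \cite{CMZ,IO}.

A second line of work, initiated by D.~Hoff \cite{Ho1}, deals with densities which are merely bounded. The velocity is then not Lipschitz, and uniqueness is delicate. It was obtained for linear pressure laws in \cite{Ho2,DM}. For general laws, Danchin, Fanelli and Paicu \cite{DFP} proved existence for $\rho_0$ close to a constant in $L^\infty$ and subcritical velocity. They needed striated regularity of $\rho_0$ for uniqueness, and left the general case open. Recently Pescatore and Violini \cite{PV} proved uniqueness on the two-dimensional torus for $C^1$ pressure laws and $u_0\in H^1$, within a class where $\dv u\in L^1_t(L^\infty)$.

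We treat both questions together, in every dimension and at critical regularity.

\begin{definition}
A \emph{Serrin solution} on $(0,T)$ is a distributional solution of \eqref{NS} such that $\rho>0$,
$$\rho,\ 1/\rho\in L^\infty((0,T)\times\R^N)\quad\text{and}\quad u\in L^2(0,T;L^\infty).$$
\end{definition}

By the equations, $\rho$ and $m=\rho u$ are then continuous on $[0,T]$ with values in $\mathcal D'$, which gives a meaning to the initial conditions. We measure the initial momentum at the scale $2^{-j}$, $j\geq0$, by
$$\omega_j(m_0)=\sup\Big\{2^{\frac{jN}2}|\langle m_0,\zeta\rangle|\ :\ x\in\R^N,\ \zeta\in C_c^\infty(B(x,2^{-j})),\ \|\n\zeta\|_{L^2}\leq1\Big\}.$$
Fix a smooth radial function $\eta\geq0$ of integral $1$, compactly supported in $\{\frac12<|x|<1\}$, and set
$$K(x)=\frac{x}{|\mathbb S^{N-1}|\,|x|^N}\int_{|y|>|x|}\eta(y)\,dy .$$
Then $K*m_0:=\sum_iK^i*m_0^i$ is $\D^{-1}\dv(m_0-\eta*m_0)$. Our main result is the following.

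\begin{theorem}\label{T1}
Let $\rho_0>0$ satisfy $\rho_0,1/\rho_0\in L^\infty$, and let $m_0$ be a distribution.
\begin{enumerate}
\item For every $T>0$, system \eqref{NS} has at most one Serrin solution on $(0,T)$.
\item Assume that
\begin{equation}\label{dini}
\sum_{j\geq0}\omega_j(m_0)^2<\infty .
\end{equation}
Then a Serrin solution exists for some $T>0$ if and only if $K*m_0\in L^\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $m_0=\dv F$, then $\omega_j(m_0)$ is controlled by the mean oscillation of $F$ at the scale $2^{-j}$. Thus \eqref{dini} is a square Dini version of the $BMO^{-1}$ condition of Koch and Tataru \cite{KT}.
\end{remark}

\begin{corollary}\label{C1}
Let $\rho_0$ be as in Theorem \ref{T1} and $1\leq q<\infty$.
\begin{enumerate}
\item If $m_0\in B^{N/q-1}_{q,1}$, or if $m_0=\rho_0u_0$ with $u_0$ in the Lorentz space $L^{N,1}$, then \eqref{NS} has a unique local Serrin solution.
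\item If $m_0\in B^{N/q-1}_{q,2}$, or if $m_0=\rho_0u_0$ with $u_0\in L^{N,2}$ (for instance $u_0\in H^{N/2-1}$), the same conclusion holds if and only if $K*m_0\in L^\infty$.
\end{enumerate}
\end{corollary}

In the scale \eqref{besov} we obtain the exact range.

\begin{theorem}\label{T2}
Let $1\leq p\leq\infty$ and $1\leq p_1<\infty$.
\begin{enumerate}
\item If $\frac1p+\frac1{p_1}>\frac1N$, then for all data \eqref{besov}, system \eqref{NS} with $m_0=\rho_0u_0$ has a unique local Serrin solution. The solutions constructed in \cite{H1,H2}, without external force, are Serrin solutions. They are therefore unique in their whole range of existence.
\item If $\frac1p+\frac1{p_1}\leq\frac1N$, there are data \eqref{besov} of arbitrarily small norm for which no Serrin solution exists on any time interval.
\end{enumerate}
\end{theorem}

\begin{remark}
The solutions of \cite{DFP} are Serrin solutions as well, so they are unique without striated regularity. At the corner $p=\infty$, the exponents $p_1<N$ are admissible, whereas existence fails in $B^0_{\infty,1}\times B^0_{N,1}$.
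\end{remark}

\begin{remark}
As in \cite{D3}, and unlike \cite{H1}, we do not include an external force. We also exclude vacuum, which is allowed in \cite{DM,PV}. We do not reprove the propagation of the Besov regularity \eqref{besov}: in the range of \cite{H1,H2}, it follows from those papers and from uniqueness.
\end{remark}

The key to Theorem \ref{T1} is a H\"older estimate, with exponent arbitrarily close to $1$, for the linearized momentum equation with a rough transported density. We combine it with three known tools: the effective velocity of \cite{H1}, Hoff's equation for the material derivative \cite{Ho1}, and the quantity $\nu\log\rho+\D^{-1}\dv(\rho u)$ of Lions \cite{Lions} and Desjardins \cite{De}. For uniqueness we compare solutions along their flows, as in \cite{Ho2,D3}. The splitting of the pressure difference into a compression part and a displacement part is that of \cite{PV}.

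The paper is organized as follows. Section \ref{S2} collects notation and facts on Besov spaces. Sections \ref{S3} and \ref{S4} contain the estimates for the momentum equation and for the density. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S5}, and Theorem \ref{T2} in Section \ref{S6}. The appendix recalls the local theory for regular data.

\section{Besov spaces and the kernel $K$}\label{S2}

We write $L^a_t(L^b)=L^a(0,t;L^b)$ and $Q_r=(-r^2,0)\times B(0,r)$. The mean of $f$ over a set $B$ is $\langle f\rangle_B$. Densities will satisfy $M^{-1}\leq\rho\leq M$. Constants $C$ may depend on $N,\mu,\lambda,M$ and $\|P\|_{W^{1,\infty}(M^{-1},M)}$, while $C_N$ depends only on $N$ and $\eta$. We put
$$\dot u=\p_tu+u\cdot\n u,\qquad G=\nu\dv u-P(\rho).$$

\subsection{Embeddings and products}

Besov spaces are nonhomogeneous, with dyadic blocks $(\D_l)_{l\geq-1}$; see \cite{BCD}. The spaces $B^{N/q-1}_{q,s}$ and $B^{N/q}_{q,s}$ increase with $q$. We also use the standard embeddings
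\begin{equation}\label{lorentz}
L^{N,s}\h B^{\frac Nq-1}_{q,s}\ \ (q>N),\qquad B^{\frac Nq-1}_{q,1}\h L^{N,1}\ \ (q<N),\qquad H^{\frac N2-1}\h L^{N,2}.
\end{equation}

\begin{proposition}\label{Pomega}
For $q<\infty$ and $s\in\{1,2\}$, we have $\|(\omega_j(m))_j\|_{\ell^s}\leq C_q\|m\|_{B^{N/q-1}_{q,s}}$.
\end{proposition}

\begin{proof}
We may assume $q\geq2$. Let $c_l=2^{l(N/q-1)}\|\D_lm\|_{L^q}$, let $r=2^{-j}$, and let $\zeta$ be as in the definition of $\omega_j$. Then $\|\zeta\|_{L^1}\leq Cr^{1+N/2}$ and $\|\n\zeta\|_{L^{q'}}\leq Cr^{N/2-N/q}$. Using the first bound for $l\leq j$ and the second for $l>j$, Bernstein's inequalities give
$$\omega_j(m)\leq C\sum_{l\leq j}2^{l-j}c_l+C\sum_{l>j}2^{(j-l)N/q}c_l .$$
Young's inequality concludes the proof.
\end{proof}

\begin{proposition}\label{Pprod}
Let $p,p_1<\infty$ and $\frac1p+\frac1{p_1}>\frac1N$. The product is continuous from $B^{N/p}_{p,1}\times B^{N/p_1-1}_{p_1,1}$ to $B^{N/q-1}_{q,1}$, where $q=\max(p,p_1,N)$.
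\end{proposition}

\begin{proof}
We may replace $p$ and $p_1$ by $\max(p,N)$ and $\max(p_1,N)$. Then $\frac1s:=\frac1p+\frac1{p_1}\in(\frac1N,1]$. Use Bony's decomposition of $au$. Since $a\in L^\infty$ and $u\in B^{-1}_{\infty,1}$, we have $T_au\in B^{N/p_1-1}_{p_1,1}$ and $T_ua\in B^{N/p-1}_{p,1}$. The remainder belongs to $B^{N/s-1}_{s,1}$, because $\frac Ns-1>0$.
\end{proof}

If $\frac1p+\frac1{p_1}=\frac1N$, the remainder converges absolutely in $L^N$, and the product is still continuous with values in $\mathcal S'$.

\subsection{The kernel}

The field $K$ is the gradient of a radial function $E$ supported in the unit ball, and $\D E=\delta_0-\eta$. For $0<r\leq1$, let $K_r=r^{1-N}K(\cdot/r)$ and $\eta_r=r^{-N}\eta(\cdot/r)$. Then $\|K_r\|_{L^1}\leq C_Nr$. The kernel $K-K_r$ is smooth, and
\begin{equation}\label{K1}
|\n^l(K-K_r)(x)|\leq C(r+|x|)^{1-N-l},\qquad K-K_r=\eta_r*K-K_r*\eta .
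\end{equation}
The identity holds because both sides are compactly supported gradients with divergence $\eta_r-\eta$. We recall that $f\mapsto\n K*f$ is bounded on $L^s$ for $1<s<\infty$, and that $K*f$ is bounded and log-Lipschitz when $f\in L^\infty$.

Finally $K=\sum_{j\geq0}H_j$, where $H_j=K_{2^{-j}}-K_{2^{-j-1}}$ is smooth and compactly supported in $B(0,2^{-j})$. By scaling,
\begin{equation}\label{K2}
|\n^lH_j|\leq C2^{j(N-1+l)},\qquad\|\n^lH_j*m_0\|_{L^\infty}\leq C2^{jl}\omega_j(m_0).
\end{equation}

\section{Estimates for a parabolic system with rough coefficients}\label{S3}

A pair $(\rho,v)$, defined on a time interval $I$, is called \emph{admissible} if
$$M^{-1}\leq\rho\leq M,\qquad\p_t\rho+\dv(\rho v)=0,\qquad\|v\|_{L^2(I;L^\infty)}\leq1 .$$
This notion is invariant under \eqref{scaling}. For such a pair we set
$$\LL z=\p_t(\rho z)+\dv(\rho v\otimes z)-\A z,\qquad \LL^*\phi=-\rho(\p_t\phi+v\cdot\n\phi)-\A\phi .$$
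The distribution $\LL z$ is defined for $z\in L^2_{loc}$. It vanishes if $z$ is constant, and it equals $\rho(\p_tz+v\cdot\n z)-\A z$ if $z$ is regular enough.

\subsection{Estimates in $L^2$}

Let $W_t$ be the space of $\phi\in L^2_t(H^2)\cap H^1(0,t;L^2)$ with $\phi(t)=0$, with the norm
$$\|\phi\|_W=\|(\p_t\phi,\n^2\phi)\|_{L^2_t(L^2)}+\|\n\phi\|_{L^\infty_t(L^2)}+t^{-1/2}\|\phi\|_{L^\infty_t(L^2)}.$$
The space $C_c^\infty([0,t)\times\R^N)$ is dense in $W_t$.

\begin{proposition}\label{Pstrong}
The operator $\LL^*:W_t\to L^2_t(L^2)$ is an isomorphism, and $\|\phi\|_W\leq C\|\LL^*\phi\|_{L^2_t(L^2)}$. The same holds for $\LL$, acting on functions which vanish at time $0$. Moreover, if $\phi\in W_t$ and $\LL^*\phi=h_0+\dv h_1$, then
\begin{equation}\label{energy}
\|\phi\|_{L^\infty_t(L^2)}+\|\n\phi\|_{L^2_t(L^2)}\leq C\big(\|h_0\|_{L^1_t(L^2)}+\|h_1\|_{L^2_t(L^2)}\big).
\end{equation}
\end{proposition}

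\begin{proof}
Multiply $\LL^*\phi=h$ by $-\p_t\phi$. This gives
$$\int\rho|\p_t\phi|^2+\frac12\frac d{dt}\int\A\phi\cdot\phi\leq C\big(\|h\|_{L^2}+\|v\|_{L^\infty}\|\n\phi\|_{L^2}\big)\|\p_t\phi\|_{L^2}.$$
Since $-\int\A\phi\cdot\phi\geq\min(\mu,\nu)\|\n\phi\|_{L^2}^2$, Gronwall's lemma bounds $\p_t\phi$ and $\n\phi$, hence $\phi$. The ellipticity of $\A$ then bounds $\n^2\phi$. The mass equation has not been used, so surjectivity follows by the method of continuity, starting from $(\rho,v)=(1,0)$. Reversing time gives the statement for $\LL$. To get \eqref{energy}, multiply by $\phi$ and test the mass equation with $|\phi|^2/2$.
\end{proof}

\begin{proposition}\label{Pdual}
There is a constant $C_0$ with the following property. Let $R\geq C_0\sqrt t$ and $\Phi(x)=\exp(-\sqrt{1+|x-x_0|^2/R^2})$. If $\Phi z\in L^2_t(L^2)$, then
$$\|\Phi z\|_{L^2_t(L^2)}\leq C\sup\Big\{\Big|\int_0^t\!\!\int z\cdot\LL^*(\Phi\phi)\Big|\ :\ \phi\in C_c^\infty([0,t)\times\R^N),\ \|\phi\|_W\leq1\Big\}.$$
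\end{proposition}

\begin{proof}
Since $|\n^l\Phi|\leq CR^{-l}\Phi$, we have
$$\|\Phi^{-1}\LL^*(\Phi\phi)-\LL^*\phi\|_{L^2_t(L^2)}\leq C\big(\sqrt t/R+t/R^2\big)\|\phi\|_W .$$
By density, the supremum may therefore be taken over the unit ball of $W_t$. Choose $\phi$ with $\LL^*\phi=\Phi z$. If $C_0$ is large, the integral is at least $\frac12\|\Phi z\|^2_{L^2_t(L^2)}$.
\end{proof}

\begin{proposition}\label{Plocal}
Let $z,F,g\in L^2(Q_1)$ satisfy $\LL z=\dv F+g$ in $Q_1$, and let $r<1$. Then the norms of $z$ in $L^\infty_tL^2_x(Q_r)$ and of $\n z$ in $L^2(Q_r)$ are at most $C_r\|(z,F,g)\|_{L^2(Q_1)}$. If $F=0$, the same bound holds for $\p_tz$ and $\n^2z$ in $L^2(Q_r)$.
\end{proposition}

\begin{proof}
Let $\chi$ be a cut-off function vanishing near the parabolic boundary of $Q_1$. Then
$$\LL(\chi z)=\chi(\dv F+g)+\rho z(\p_t\chi+v\cdot\n\chi)-[\A,\chi]z=\dv F'+g',$$
where $\|F'\|_{L^2(L^2)}+\|g'\|_{L^1(L^2)}\leq C\|(z,F,g)\|_{L^2(Q_1)}$. By density, this equation can be tested with the solution $\phi$ of $\LL^*\phi=h_0+\dv h_1$ vanishing at the final time, for smooth compactly supported $h_0,h_1$. The first claim follows from \eqref{energy} by duality.

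If $F=0$, take $\chi$ supported in a smaller cylinder. By the first claim, $\LL(\chi z)\in L^2(L^2)$. Proposition \ref{Pstrong} provides a strong solution with this right-hand side and zero initial value. It coincides with $\chi z$, by the same duality argument.
\end{proof}

\subsection{The H\"older estimate}

The next proposition is the basic tool of the paper. Its proof uses the compactness method, in the spirit of \cite{Caf}. For densities independent of time, related estimates can be found in \cite{Xu}.

\begin{proposition}\label{Pholder}
Let $0<\sigma<1$ and $\frac{N+2}{1-\sigma}\leq q\leq\infty$. There is $\e_0>0$ such that, if $(\rho,v)$ is admissible on $(-1,0)$, $\|v\|_{L^2(L^\infty)}\leq\e_0$, and $z\in L^2(Q_1)$ solves $\LL z=\dv F$ in $Q_1$, then
$$\|z\|_{C^{\sigma/2,\sigma}_{t,x}(Q_{1/2})}\leq C\big(\|z\|_{L^2(Q_1)}+\|F\|_{L^q(Q_1)}\big).$$
\end{proposition}

\begin{proof}
\emph{Step 1.} Assume that $v=0$ and $F=0$, so that $\rho=\rho(x)$. Then all the time derivatives $\p_t^kz$ solve the same system. By Proposition \ref{Plocal} and induction, they are bounded in $L^\infty_tL^2_x$ on smaller cylinders. Moreover $\A\p_t^kz=\rho\,\p_t^{k+1}z$. If all the $\p_t^kz$ are locally bounded in $L^\infty_tL^s_x$ for some $2\leq s<\infty$, interior elliptic estimates bound them in $L^\infty_tW^{2,s}_x$, and Sobolev embedding raises $s$. After finitely many iterations we get
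$$|\p_tz|+|\n z|\leq C\|z\|_{L^2(Q_1)}\quad\text{in }Q_{1/2}.$$
We can therefore fix $\vartheta\in(0,\frac12)$ so that, for every such solution, $\langle|z|^2\rangle_{Q_1}\leq1$ implies $\langle|z-z(0,0)|^2\rangle_{Q_\vartheta}\leq\frac12\vartheta^{2\sigma}$.

\emph{Step 2.} We claim that, for $\e_0$ small,
\begin{equation}\label{decay}
\langle|z|^2\rangle_{Q_1}\leq1\ \text{ and }\ \|F\|_{L^q(Q_1)}\leq\e_0\quad\Longrightarrow\quad\inf_{c\in\R^N}\langle|z-c|^2\rangle_{Q_\vartheta}\leq\vartheta^{2\sigma}.
\end{equation}
Otherwise there are counterexamples $(\rho_n,v_n,z_n,F_n)$ with $v_n\to0$ and $F_n\to0$. By Proposition \ref{Plocal}, $z_n$ is bounded in $L^\infty L^2\cap L^2H^1$ on $Q_r$ for each $r<1$. Along a subsequence, $z_n\rightharpoonup z$ and $\rho_n\rightharpoonup\bar\rho$, and $\bar\rho$ does not depend on time.

The equations bound $\p_t\rho_n$ and $\p_t(\rho_nz_n)$ in $L^2H^{-1}$ on $Q_r$. By the Aubin--Lions lemma, $\rho_n$ and $\rho_nz_n$ converge strongly in this space. Pairing them with $z_n$, which converges weakly in $L^2H^1$, we find first $\rho_nz_n\rightharpoonup\bar\rho z$, and then $\int\!\!\int\chi\rho_n|z_n|^2\to\int\!\!\int\chi\bar\rho|z|^2$ for all $\chi\in C_c^\infty(B(0,1))$, the time integral being taken over $(-r^2,0)$. Hence $\int\!\!\int\chi\rho_n|z_n-z|^2\to0$, and $z_n\to z$ in $L^2(Q_\vartheta)$. Since $\bar\rho\,\p_tz=\A z$ in $Q_1$, this contradicts Step 1.

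\emph{Step 3.} Let $c$ realize the infimum in \eqref{decay}. Since $\LL c=0$, the function $\vartheta^{-\sigma}(z(\vartheta^2t,\vartheta x)-c)$ solves a system of the same type, with drift $\vartheta v(\vartheta^2t,\vartheta x)$ and source $\vartheta^{1-\sigma}F(\vartheta^2t,\vartheta x)$. The norms of the drift and of the source have not increased. So \eqref{decay} can be iterated, and $\inf_c\langle|z-c|^2\rangle_{Q_{\vartheta^k}}\leq\vartheta^{2k\sigma}$ for all $k$. Apply this around each point of $Q_{1/2}$, after normalizing $z$. Campanato's characterization of H\"older spaces gives the result.
\end{proof}

\subsection{Regularity of Serrin solutions}

From now on, $\e_0=\e_0(M)\leq1$ is such that Proposition \ref{Pholder} applies to both
$$(\sigma,q)=\Big(1-\frac1{2N+3},\,\infty\Big)\quad\text{and}\quad(\sigma,q)=\Big(\frac12,\,2N+4\Big).$$
A Serrin solution on $(0,T)$ is called \emph{small} if $T\leq1$, $M^{-1}\leq\rho\leq M$ and $\|u\|_{L^2_T(L^\infty)}\leq\e_0$. Every Serrin solution is small on a short time interval, for a suitable $M$. We set
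$$A(t)=t+\sup_x\Big(t^{-N/2}\int_{t/2}^t\int_{B(x,\sqrt t)}|u|^2\Big)^{1/2}.$$
Since $A(t)\leq t+C\|u\|_{L^2(t/2,t;L^\infty)}$, Fubini's theorem gives
\begin{equation}\label{Aprop}
\sup_{t\leq T}A(t)^2+\int_0^TA(t)^2\,\frac{dt}t\leq C\big(T^2+\|u\|^2_{L^2_T(L^\infty)}\big).
\end{equation}

\begin{proposition}\label{Preg}
Let $(\rho,u)$ be a small Serrin solution. For each $s>0$, the velocity is locally $H^1$ on $[s,T]\times\R^N$, and it is H\"older continuous there with a norm depending only on $s$ and $M$. Moreover $\rho\dot u=\A u-\n P(\rho)$, and for almost every $t$,
\begin{gather}
\sqrt t\,\|u(t)\|_{L^\infty}+t\|G(t)\|_{L^\infty}+t^{3/2}\|\dot u(t)\|_{L^\infty}\leq CA(t),\label{reg1}\\
|u(t,x)-u(t,x')|\leq C|x-x'|\Big(\frac{A(t)}t+\log\Big(e+\frac{\sqrt t}{|x-x'|}\Big)\Big).\label{reg2}
\end{gather}
\end{proposition}

\begin{proof}
Fix $t$ and let $A=A(t)\leq C$. Translate time by $t$ and apply \eqref{scaling} with $r=\sqrt{t/2}$. We obtain a solution on $(-1,0)$, still denoted $(\rho,u)$. Its pressure law has $W^{1,\infty}$ norm at most $Ct\leq CA$, and $u$ has $L^2$ norm at most $CA$ on every unit cylinder. Below, all norms are local in space, uniformly with respect to the center, and each step shortens the time interval by a fixed factor. We write $P=P(\rho)$ and use the operator $\LL$ of the pair $(\rho,u)$.

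\emph{Step 1: the velocity.} We have $\LL u=-\n P$. By Propositions \ref{Plocal} and \ref{Pholder}, $\n u$ is bounded by $CA$ in $L^2$, and so is $u$ in $C^{\sigma/2,\sigma}$ with $\sigma=1-\frac1{2N+3}$. A bounded solution of the mass equation with velocity in $L^2(H^1_{loc})$ is renormalized \cite{DL}. Approximating the pressure law by $C^1$ functions, we get
\begin{equation}\label{press}
\p_tP+\dv(Pu)=\beta\dv u,\qquad\|\beta\|_{L^\infty}\leq CA .
\end{equation}

\emph{Step 2: the effective velocity.} Let $b=\nu^{-1}K*P$ and $w=u-b$. Since $b$ is a gradient, $\A b=\n(P-\eta*P)$. The field $b$ is bounded and log-Lipschitz in space, with norm at most $Ct$, and $\n b$ is bounded by $C_sA$ in $L^s$ for all $s<\infty$. By \eqref{press}, $\p_tb$ is bounded by $CA$ in $L^2$. Therefore
$$\LL w=-\rho(\p_tb+u\cdot\n b)-\n\eta*P$$
is bounded by $CA$ in $L^2$. By Proposition \ref{Plocal}, so are $\p_tw$ and $\n^2w$, hence also $\p_tu$ and $\dot u$. In particular $\rho\dot u=\A u-\n P$.

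Let $\mathcal M$ be the maximal operator. For a compactly supported function $f$, comparing $\n f$ with its mollification at scale $\ell$ gives
$$|\n f|\leq C\big(\ell\,\mathcal M(\n^2f)+\ell^{\sigma-1}\|f\|_{C^\sigma}\big)\qquad\text{for all }\ell>0.$$
Optimizing in $\ell$, we find $|\n f|^{2N+4}\leq C\|f\|_{C^\sigma}^{2N+3}\mathcal M(\n^2f)$. Apply this to $w$ multiplied by a spatial cut-off, square and integrate. It follows that $\n w$, hence $\n u$, is bounded by $CA$ in $L^{4N+8}_{t,x}$.

\emph{Step 3: the material derivative.} Write $\rho\dot u^i=\p_jS^{ij}$, with $S^{ij}=\mu\p_ju^i+((\lambda+\mu)\dv u-P)\delta_{ij}$. As $u\in H^1$ and $S,\dv S\in L^2$, the following identities hold in the sense of distributions:
\begin{align*}
\p_t(\rho\dot u^i)+\p_k(\rho u^k\dot u^i)&=\p_j\big(\p_tS^{ij}+\p_k(u^kS^{ij})\big)-\p_k(\p_ju^kS^{ij}),\\
\p_t\p_ju^i+\p_k(u^k\p_ju^i)&=\p_j\dot u^i+\dv u\,\p_ju^i-\p_ju^k\p_ku^i .
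\end{align*}
Together with \eqref{press}, they give $\LL\dot u=\dv F$ with $|F|\leq C(|\n u|^2+A|\n u|)$. By Step 2, $F$ is bounded by $CA$ in $L^{2N+4}$. Proposition \ref{Pholder} yields $|\dot u|\leq CA$.

Finally $\A w=\rho\dot u+\n\eta*P$ is bounded by $CA$, so $|\n w|\leq CA$ by elliptic regularity. Since $G=\nu\dv w-\eta*P$ and $u=w+b$, scaling back gives \eqref{reg1} and \eqref{reg2}.
\end{proof}

\section{The density along the flow}\label{S4}

In this section $(\rho,u)$ is a small Serrin solution and $m=\rho u$. We set $\psi=K*m$ and
\begin{gather*}
\CC(t,x)=\sum_{i,k}\int\p_kK^i(x-x')\big(u^k(t,x)-u^k(t,x')\big)m^i(t,x')\,dx',\\
\Gamma=\CC-\eta*G-P(\rho)=\CC-\nu\n\eta*u+\eta*P(\rho)-P(\rho).
\end{gather*}
The integral defining $\CC$ converges absolutely for $t>0$, by \eqref{reg2}.

\begin{proposition}\label{Pflow}
The equation $X(t,y)=y+\int_0^tu(s,X(s,y))\,ds$ has a unique solution. Each $X(t,\cdot)$ is a homeomorphism, $|X(t,y)-y|\leq\sqrt t$, and
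\begin{equation}\label{push}
\int f(X(t,y))\rho_0(y)\,dy=\int f(x)\rho(t,x)\,dx\qquad\text{for all }f\geq0.
\end{equation}
For almost every $y$, the function $\varrho(t,y)=\rho(t,X(t,y))$ is locally Lipschitz on $(0,T]$, and
\begin{equation}\label{key}
\frac d{dt}\big(\nu\log\varrho+\psi(t,X)\big)=\Gamma(t,X).
\end{equation}
\end{proposition}

\begin{proof}
Trajectories exist because $u$ is continuous in $x$ and belongs to $L^1_T(L^\infty)$. For positive times they are unique, forward and backward, by \eqref{reg2} and Osgood's lemma. Consider two trajectories with the same position at $t=0$, and let $\sqrt t\,d(t)$ be their distance. Then $d(t)\leq2\|u\|_{L^2_t(L^\infty)}\to0$ as $t\to0$. For small $t$ we have $CA(t)\leq\frac12$ in \eqref{reg2}, so that $d'\leq Cd\log(e+1/d)$. Hence $d=0$. It follows that $X(t,\cdot)$ is a bijection. Uniqueness and Ascoli's theorem show that it is a homeomorphism.

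On $[s,T]$ with $s>0$, the field $u$ is bounded, belongs to $L^2(H^1_{loc})$, and has bounded divergence. By the DiPerna--Lions theory \cite{DL}, its flow carries the measure $\rho(s)dx$ to $\rho(t)dx$, and $\frac d{dt}\log\rho=-\dv u$ along almost every trajectory. Letting $s\to0$ gives \eqref{push}. In particular $X(t,\cdot)$ preserves null sets, and
$$\nu\frac d{dt}\log\varrho=-(G+P(\rho))(t,X).$$

Next, $\p_tm=\rho\dot u-\dv(u\otimes m)$. Differentiate $((K-K_r)*m)(t,X)$ in time and let $r\to0$. This gives
$$\frac d{dt}\psi(t,X)=(K*(\rho\dot u)+\CC)(t,X).$$
Since $\dv(\rho\dot u)=\D G$, we have $K*(\rho\dot u)=E*\D G=G-\eta*G$. Adding the two equations proves \eqref{key}.
\end{proof}

We now use \eqref{dini}. Fix $\gamma\in\ell^2$ with $\gamma_j\geq\omega_j(m_0)+4^{-j}$. For $0<t\leq1$, let $J(t)$ be the integer such that $4^{-J(t)-1}<t\leq4^{-J(t)}$, and put
$$\tau(t)=\Big(\sum_{j\geq J(t)}\gamma_j^2\Big)^{1/2},\qquad\beta_j(t)=\min(\gamma_j,\tau(t)),\qquad\Sigma(t)=\sqrt t+\tau(t)+\sum_{j\geq0}\beta_j(t)^2 .$$
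The function $\Sigma$ depends only on $\gamma$. By dominated convergence, $\Sigma(t)\to0$ as $t\to0$.

\begin{proposition}\label{Pbounds}
Let $\psi_0=K*m_0$. With constants $C$ which may also depend on $\|\gamma\|_{\ell^2}$, we have for $0<t\leq T$
\begin{gather}
A(t)\leq C\gamma_{J(t)},\qquad\|u\|_{L^2_t(L^\infty)}\leq C\tau(t),\label{b1}\\
\|\psi(t)\|_{L^\infty}\leq\|\psi_0\|_{L^\infty}+C_N\gamma_0+C\Sigma(t),\label{b2}\\
\sup_y\int_0^t|\Gamma(s,X(s,y))|\,ds\leq C\Sigma(t).\label{b3}
\end{gather}
In \eqref{b2} the right-hand side may be infinite.
\end{proposition}

\begin{proof}
\emph{The velocity.} Let $r=2^{-j}$ and $t\leq\min(T,r^2)$. Take $\Phi$ and $\phi$ as in Proposition \ref{Pdual}, with $R=C_0r$, and let $\zeta=\Phi\phi$. The momentum equation reads
$$\int_0^t\!\!\int u\cdot\LL^*\zeta=\langle m_0,\zeta(0)\rangle+\int_0^t\!\!\int P(\rho)\dv\zeta .$$
Use a partition of unity subordinate to balls $B_k$ of radius $r$ with bounded overlap. Since $\sum_k\sup_{B_k}\Phi^2\leq C$, we get
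$$|\langle m_0,\zeta(0)\rangle|\leq Cr^{N/2}\omega_j\sum_k\big\||\n\zeta(0)|+r^{-1}|\zeta(0)|\big\|_{L^2(B_k)}\leq Cr^{N/2}\omega_j\|\phi\|_W .$$
The pressure term is at most $Ctr^{N/2}\|\phi\|_W$. Proposition \ref{Pdual} therefore gives
$$\int_0^t\langle|u|^2\rangle_{B(x_0,2r)}\,ds\leq C\gamma_j^2 .$$
The choice $j=J(t)$ proves the first bound in \eqref{b1}, and the second follows from \eqref{reg1}. Combining these estimates, we obtain for all $j\geq0$, all $t\leq T$ and all $x$,
\begin{equation}\label{carleson}
\int_0^{\min(t,4^{-j})}\langle|u|^2\rangle_{B(x,2^{1-j})}\,ds\leq C\beta_j(t)^2 .
\end{equation}

\emph{The momentum.} Let $J=J(t)$, $j\leq J$ and $l\in\{0,1\}$. Convolve the momentum equation with $\n^lH_j$ and integrate in time. By \eqref{K2} and \eqref{carleson},
\begin{equation}\label{mom}
2^{-jl}\|\n^lH_j*(m(t)-m_0)\|_{L^\infty}\leq C\big(2^{j-J}\beta_j(t)+\beta_j(t)^2+t\big).
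\end{equation}
With $r=2^{-J-1}$, the identity in \eqref{K1} gives
$$\psi(t)=K_r*m(t)+\sum_{j\leq J}H_j*(m(t)-m_0)+\eta_r*\psi_0-K_r*(\eta*m_0).$$
The first term is at most $C\gamma_J$, by \eqref{reg1} and \eqref{b1}. The sum is at most $C\Sigma(t)$, by \eqref{mom}. The last two terms are at most $\|\psi_0\|_{L^\infty}+C_N\gamma_0$. This proves \eqref{b2}.

\emph{The commutator.} The terms of $\Gamma$ other than $\CC$ contribute at most $C\sqrt t$ to \eqref{b3}. Let $0<s\leq t$ and $i=J(s)$. In the definition of $\CC(s,x)$, write $K=K_{2^{-i-1}}+\sum_{j\leq i}H_j$. By \eqref{reg1} and \eqref{reg2}, the first kernel contributes at most $CA(s)^2/s$. By \eqref{K2} and \eqref{mom}, $|\n H_j*m(s)|\leq C2^j\gamma_j$ for $j\leq i$. Hence
$$|\CC(s,x)|\leq C4^i\gamma_i\sum_{j\leq i}2^{j-i}\gamma_j+C\sum_{j\leq i}\langle|u(s)|^2\rangle_{B(x,2^{-j})}.$$
By the Cauchy--Schwarz and Young inequalities, the integral of the first term over $(0,t)$ is at most $C\tau(t)\|\gamma\|_{\ell^2}$. In the second term take $x=X(s,y)$. For $j\leq i$ we have $B(x,2^{-j})\subset B(y,2^{1-j})$, so \eqref{carleson} bounds its integral by $C\sum_j\beta_j(t)^2$. This proves \eqref{b3}.
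\end{proof}

\section{The proof of Theorem \ref{T1}}\label{S5}

\subsection{Strategy}

Identity \eqref{key} governs the three parts of the proof. Read forward in time, it bounds the density in terms of $\psi_0$, and it gives strong compactness of the density. Read backward, it shows that $\psi_0$ must be bounded. Written for two solutions, it controls the difference of their densities along the flows, with a loss of two logarithms. This loss is harmless, because the pressure is of lower order for the scaling.

\subsection{Proof of the existence}

Assume \eqref{dini} and $\psi_0=K*m_0\in L^\infty$.

\subsubsection*{Approximate solutions}

Let $\chi$ be smooth, supported in $B(0,2)$ and equal to $1$ on $B(0,1)$, and let $\chi_n=\chi(\cdot/n)$. Let $m_0^n$ be the $8n$-periodic extension of $\eta_{1/n}*(\chi_nm_0)$. Let $\rho_0^n$ be obtained by extending periodically the restriction of $\rho_0$ to $[-4n,4n)^N$, and convolving with $\eta_{1/n}$.

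By Poincar\'e's inequality, $\omega_j(m_0^n)\leq C_N\omega_j(m_0)$. Hence a single sequence $\gamma\in\ell^2$ serves for all $n$. Moreover
$$|K*(\chi_nm_0)-\chi_n\psi_0|(x)\leq\sum_j\big|\langle m_0,H_j(x-\cdot)(\chi_n-\chi_n(x))\rangle\big|\leq C_N\sum_j2^{-j}\omega_j(m_0).$$
So $\psi_0^n=K*m_0^n$ is bounded in $L^\infty$ by a constant $B$ independent of $n$. Also $m_0^n\to m_0$ in $\mathcal D'$, and $(\rho_0^n,\psi_0^n)\to(\rho_0,\psi_0)$ almost everywhere.

Fix $q>N+2$. Lemma \ref{Llocal} of the appendix provides a maximal periodic solution $(\rho^n,u^n)$ on $[0,T_n)$, with $\rho^n$ continuous in time with values in $W^{1,q}$, and $\p_tu^n,\n^2u^n\in L^q_{loc}$.

\subsubsection*{Uniform bounds}

Define $M$ by
$$\nu\log M=\nu\|\log\rho_0\|_{L^\infty}+2B+C_N\gamma_0+2,$$
where $C_N$ is the constant in \eqref{b2}. This fixes $\e_0$ and the constants $C$. As long as $(\rho^n,u^n)$ is a small Serrin solution, we can integrate \eqref{key} from $t=0$:
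\begin{equation}\label{key0}
\nu\log\varrho^n(t,y)=\nu\log\rho_0^n(y)+\psi_0^n(y)-\psi^n(t,X^n)+\int_0^t\Gamma^n(s,X^n)\,ds .
\end{equation}
Proposition \ref{Pbounds} then gives
$$\nu\|\log\rho^n(t)\|_{L^\infty}\leq\nu\log M-2+C\Sigma(t),\qquad\|u^n\|_{L^2_t(L^\infty)}\leq C\Sigma(t).$$
Choose $T\leq1$ with $C\Sigma(T)\leq\e_0/2$. By continuity in time, the solution remains small on $[0,\min(T,T_n))$.

Suppose that $T_n\leq T$. In this paragraph, constants depend on $n$. On $[T_n/2,T_n)$ the fields $u^n$ and $\dot u^n$ are bounded, by \eqref{reg1}. The momentum equation gives $\|\n^2u^n\|_{L^q}\leq C(1+\|\n\rho^n\|_{L^q})$. By \eqref{reg2} and Morrey's inequality, $\|\n u^n\|_{L^\infty}\leq C\log(e+\|\n^2u^n\|_{L^q})$. The mass equation then shows that $Y=e+\|\n\rho^n\|_{L^q}$ satisfies $Y'\leq CY\log Y$. So $(\rho^n,u^n)$ is bounded in $W^{1,q}\times W^{2,q}$ up to time $T_n$, and Lemma \ref{Llocal} continues it beyond $T_n$. This is a contradiction. Hence $T_n>T$.

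\subsubsection*{Compactness}

We use Propositions \ref{Preg} and \ref{Pbounds}. Along a subsequence:
\begin{itemize}
\item $u^n\to u$ locally uniformly on $(0,T]\times\R^N$, and $\|u^n(t)\|_{L^\infty}\leq C\gamma_{J(t)}/\sqrt t$, which belongs to $L^2(0,T)$;
\item $\rho^n(t)\rightharpoonup\rho(t)$ weakly-$*$ for every $t$, by the mass equation;
\item $P(\rho^n)$ converges weakly-$*$ in $L^\infty((0,T)\times\R^N)$.
\end{itemize}
The limit $u$ satisfies \eqref{reg2} with $C\gamma_{J(t)}$ in place of $A(t)$. Its trajectories are therefore unique, as in Proposition \ref{Pflow}. By Ascoli's theorem, $X^n$ and its inverse converge locally uniformly to the flow $X$ of $u$ and to its inverse.

It remains to prove that the densities converge strongly. Write \eqref{key0} as
$$\nu\log\varrho^n(t,y)+\int_0^tP(\varrho^n(s,y))\,ds=B^n(t,y).$$
The functions $B^n$ are uniformly bounded. We claim that, for almost every $y$, $B^n(t,y)$ converges for all $t>0$. Indeed, for fixed $s>0$, the quantities $\psi^n$, $\CC^n$ and $\n\eta*u^n$ at the point $(s,X^n(s,y))$ are integrals of $\rho^n(s)$, or of $1$, against functions which converge in $L^1$. Hence they converge. Similarly $\int_0^t(\eta*P(\rho^n))(s,X^n)\,ds$ converges. Times close to $0$ contribute uniformly little, by \eqref{b3}. This proves the claim.

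Since $P$ is Lipschitz on $[M^{-1},M]$, Gronwall's lemma and dominated convergence show that $\varrho^n(t,y)$ is a Cauchy sequence. Let $\varrho$ be its limit. Now $\rho^n(t)=\varrho^n(t)\circ X^n(t)^{-1}$, and by \eqref{push} the maps $X^n(t)$ change measures by a factor at most $M^2$. Approximating $\varrho(t)$ in $L^1_{loc}$ by continuous functions, we see that $\rho^n(t)$ converges in $L^1_{loc}$. We can thus pass to the limit in the weak formulation of \eqref{NS}, including the initial data. The limit $(\rho,u)$ is a Serrin solution.

\begin{remark}
Identity \eqref{key0} passes to the limit, so the same argument gives continuous dependence. Consider data with a common sequence $\gamma$ and with $\log\rho_0^n$, $K*m_0^n$ bounded in $L^\infty$. Suppose that these two functions converge almost everywhere, and that $m_0^n$ converges in $\mathcal D'$. Then, on a common time interval, the densities converge in $L^1_{loc}$ and the velocities converge locally uniformly for $t>0$.
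\end{remark}

\subsection{Necessity of the condition $K*m_0\in L^\infty$}

Assume \eqref{dini}, and let $(\rho,u)$ be a Serrin solution. After reducing $T$, it is small and $u(T)$ is bounded. Integrate \eqref{key} between $s$ and $T$, and use \eqref{b3}:
$$\|\psi(s)\|_{L^\infty}\leq\|\psi(T)\|_{L^\infty}+2\nu\log M+C\Sigma(T)\qquad(0<s<T).$$
As $s\to0$, $\psi(s)$ tends to $K*m_0$ in $\mathcal D'$. Hence $K*m_0\in L^\infty$.

\subsection{Proof of the uniqueness}

Let $(\rho_i,u_i)$, $i=1,2$, be two Serrin solutions with the same data. Nothing is assumed on $m_0$. By weak continuity and translation in time, it suffices to prove that they agree on some interval $[0,T]$. We take $T\leq\min(e^{-1},C_0^{-2})$ so that both solutions are small, and we shall reduce $T$ further. Constants do not depend on $T$, nor on the parameters $\delta$ and $k$ introduced below. Let
$$\kappa(t)=\frac{A_1(t)+A_2(t)}{\sqrt t},\qquad\e=\sup_{t\leq T}\sqrt t\,\kappa(t)+\|\kappa\|_{L^2(0,T)} .$$
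By \eqref{Aprop}, $\e\to0$ as $T\to0$, and we assume $\e\leq1$. By \eqref{reg1}, $|u_i|\leq C\kappa$ and $|\dot u_i|\leq C\kappa/t$.

Let $\delta=\delta(t)\in(0,e^{-1}]$ be a function to be chosen, and let $\Lambda=\log(1/\delta)\geq1$. Since $s\log(e+1/s)\leq\Lambda s+\delta$ for $s>0$, inequality \eqref{reg2} gives
\begin{equation}\label{LL}
|u_i(t,x)-u_i(t,x')|\leq C\Big(\frac\e t+\Lambda\Big)|x-x'|+C\delta .
\end{equation}

Let $U_i=u_i(t,X_i)$. By mollification and \eqref{push}, $\p_tU_i=\dot u_i(t,X_i)$ for $t>0$. We set
$$\xi=X_1-X_2,\qquad V=U_1-U_2=\p_t\xi,\qquad\Theta=\log\varrho_1-\log\varrho_2 .$$
Take $\Phi$ as in Proposition \ref{Pdual}, with $x_0=0$ and $R=1$, and write $\|f\|_*=\|\Phi f\|_{L^2}$. By Proposition \ref{Pflow}, $\|f\circ X_i\|_*$ and $\|f\|_*$ are comparable. The quantities to be estimated are
$$Z(t)=\|V(t)\|_*,\qquad D(t)=\|\xi(t)\|_*\leq\int_0^tZ,\qquad\theta(t)=\|\Theta(t)\|_* .$$
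We know that $Z\in L^2(0,T)$, $D\leq C\sqrt t$ and $\theta\leq C$. For $k\geq0$, let $\|f\|_k=\|t^{-k}f\|_{L^2(0,T)}$. Hardy's inequality reads
\begin{equation}\label{hardy}
\Big\|\frac1t\int_0^tf\Big\|_k\leq\frac{\|f\|_k}{k+\frac12},\qquad\text{and}\qquad\Big\|\int_0^tf\Big\|_k\leq\frac{\|tf\|_k}{k-\frac12}\quad\text{if }k>\tfrac12 .
\end{equation}

\subsubsection*{Difference of the velocities}

We claim that, if $T$ is small, then for all $k\geq0$
\begin{equation}\label{U1}
\|Z\|_k\leq C\|\Lambda D+\delta+t^{1/4}\theta\|_k .
\end{equation}

We first record a consequence of the maximal function inequality, as used in \cite{CD,PV}. For smooth $f$,
$$|f(X_1)-f(X_2)|\leq C|\xi|\big(\mathcal M(\n f)(X_1)+\mathcal M(\n f)(X_2)\big).$$
As $|\xi|\leq2$, the maximal function may be restricted to balls of bounded radius. It is then bounded on $L^2$ with the weight $\Phi^{-1}$, and \eqref{push} gives
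\begin{equation}\label{maximal}
\int|f(X_1)-f(X_2)|\,dy\leq CD\,\|\Phi^{-1}\n f\|_{L^2}.
\end{equation}

Fix $t\leq T$ and $\phi\in C_c^\infty([0,t)\times\R^N)$. Let $\zeta=\Phi\phi$ and
$$I(s)=\int\rho_0V\cdot\zeta(s,X_1)\,dy=\int(m_1-m_2)\cdot\zeta\,dx-\int\rho_0U_2\cdot\big(\zeta(X_1)-\zeta(X_2)\big)dy .$$
Then $I(t)=0$. Also $I(s)\to0$ as $s\to0$, because the data coincide and $|U_2||\xi|\leq C\sqrt s\,\kappa(s)\to0$.

Define $\widetilde V$ and $\widetilde Y$ by $\widetilde V(X_1)=V$ and $\widetilde Y(X_1)=u_2(X_1)-u_2(X_2)$, so that $u_1-u_2=\widetilde V-\widetilde Y$. Let $\LL_1^*$ be associated with $(\rho_1,u_1)$, and let $P_i=P(\rho_i)$. Differentiating the first expression for $I$, we get
\begin{align*}
I'={}&\int\rho_1\widetilde V\cdot(\p_s\zeta+u_1\cdot\n\zeta)+\int(\rho_1\dot u_1-\rho_2\dot u_2)\cdot\zeta-\mathcal R\\
={}&-\int\widetilde V\cdot\LL_1^*\zeta-\int\widetilde Y\cdot\A\zeta+\int(P_1-P_2)\dv\zeta-\mathcal R,
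\end{align*}
where $\mathcal R=\int\rho_0\,\dot u_2(X_2)\cdot(\zeta(X_1)-\zeta(X_2))\,dy$. We estimate the last three terms.

By \eqref{LL}, $\|\widetilde Y\|_*\leq C((\e/s+\Lambda)D+\delta)$. By \eqref{maximal}, $|\mathcal R|\leq C\kappa s^{-1}D\|\phi\|_{H^1}$. Finally, with $\pi(\rho)=P(\rho)/\rho$,
$$\int(P_1-P_2)\dv\zeta=\int\rho_0\big(\pi(\varrho_1)\dv\zeta(X_1)-\pi(\varrho_2)\dv\zeta(X_2)\big)dy .$$
By \eqref{maximal}, this is at most $C\theta\|\phi\|_{H^1}+CD\|\phi\|_{H^2}$ in absolute value.

Integrate over $(0,t)$ and apply Proposition \ref{Pdual}. Since $\|\kappa\|_{L^2}\leq\e$, we obtain
$$\|Z\|_{L^2(0,t)}\leq C\e\|D/s\|_{L^2(0,t)}+C\|\Lambda D+\delta\|_{L^2(0,t)}+C\|\theta\|_{L^1(0,t)} .$$
For small $T$, Hardy's inequality allows us to absorb the first term. The last one is at most $C\|s^{1/4}\theta\|_{L^2(0,t)}$. This proves \eqref{U1} for $k=0$, on every interval $(0,t)$. For $k>0$, square these inequalities and use the identity $s^{-2k}=T^{-2k}+\int_s^T2k\,t^{-2k-1}dt$.

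\subsubsection*{Difference of the densities}

By \eqref{key}, for $t>0$,
\begin{equation}\label{diffkey}
\p_t(\nu\Theta+\Psi)=\Xi,\qquad\text{where}\quad\Psi=\psi_1(X_1)-\psi_2(X_2),\quad\Xi=\Gamma_1(X_1)-\Gamma_2(X_2).
\end{equation}
We claim that
\begin{align}
\|\Psi\|_*&\leq CZ+Ct^{-1/2}(\Lambda D+\delta),\label{U2}\\
\|\Xi\|_*&\leq Ct^{-1/2}\Big(\theta+\Lambda Z+\Big(\frac1t+\Lambda\Big)(\Lambda D+\delta)\Big).\label{U3}
\end{align}

Fix $t$. A prime denotes evaluation at $y'$, and $a_i=X_i-X_i'$. By \eqref{push},
\begin{gather*}
\psi_i(X_i)=\int K(a_i)\cdot U_i'\,\rho_0'\,dy',\qquad\CC_i(X_i)=\int\big((U_i-U_i')\cdot\n\big)K(a_i)\cdot U_i'\,\rho_0'\,dy'.
\end{gather*}
Write $K=K_\delta+H$. By \eqref{reg1} and \eqref{reg2}, $K_\delta$ contributes at most $C\kappa\delta$ to $\psi_i$, and at most $C\kappa\delta(t^{-1}+\Lambda)$ to $\CC_i$. To treat $H$, set
$$\mathcal K(y,y')=\sum_{i=1,2}(\delta+|a_i|)^{-N}\mathbf 1_{|a_i|\leq1}.$$
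This kernel is symmetric and supported in $\{|y-y'|\leq3\}$, and $\int\mathcal K\,dy'\leq C\Lambda$ by \eqref{push}. By Schur's test, it defines an operator of norm at most $C\Lambda$ for $\|\cdot\|_*$. In the same way, the kernels $|H(a_i)|$ define operators of norm at most $C$.

Consider a pair $(y,y')$ with $|a_1|\leq|a_2|$; the other case is symmetric. For $l=0,1$, estimate \eqref{K1} gives
$$|\n^lH(a_1)-\n^lH(a_2)|\leq C(|\xi|+|\xi'|)(\delta+|a_1|)^{-l}\mathcal K .$$
Indeed, use the mean value theorem if $|a_1-a_2|\leq\frac12(\delta+|a_1|)$, and the triangle inequality otherwise. The case $l=0$ yields \eqref{U2}. Next, \eqref{LL} implies $|U_1-U_1'|\leq C(t^{-1}+\Lambda)(\delta+|a_1|)$. So the difference of the two integrands in $\CC_i(X_i)$, with $H$ in place of $K$, is at most
\begin{multline*}
C\kappa\,|\n H(a_1)-\n H(a_2)|\,|U_1-U_1'|+C\kappa\,|\n H(a_2)|\,(|V|+|V'|)\\
\leq C\kappa\Big(\big(t^{-1}+\Lambda\big)(|\xi|+|\xi'|)+|V|+|V'|\Big)\mathcal K .
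\end{multline*}
As $\kappa\leq t^{-1/2}$, the contribution of $\CC$ to $\Xi$ satisfies \eqref{U3}. The other terms of $\Gamma_i(X_i)$ are
$$-\nu\int\n\eta(a_i)\cdot\frac{U_i'}{\varrho_i'}\,\rho_0'\,dy',\qquad\int\eta(a_i)\pi(\varrho_i')\,\rho_0'\,dy',\qquad-P(\varrho_i).$$
Their differences are at most $C(Z+(1+\kappa)(\theta+D))$ in the norm $\|\cdot\|_*$. This proves \eqref{U3}.

\subsubsection*{Conclusion}

We show that, for some $T$ independent of $k$,
\begin{equation}\label{induction}
\|Z\|_k\leq1\qquad\text{for all }k\in\tfrac23+\tfrac18\mathbb N .
\end{equation}
Put $\ell=\log(1/t)\geq1$. First apply \eqref{U1} with $\delta=t$. Since $D\leq C\sqrt t$ and $\theta\leq C$, we get $\|Z\|_{2/3}\leq C\|t^{1/4}\|_{2/3}\leq CT^{1/12}$. So \eqref{induction} holds for $k=\frac23$.

Assume that $\|Z\|_k\leq1$ for some $k\geq\frac23$. Choose $\delta=t^{k+1}$, so that $\Lambda=(k+1)\ell$, and let
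$$g=Z+(k+1)\frac Dt+t^k .$$
By \eqref{hardy}, $\|g\|_k\leq4$. Moreover $\Lambda D+\delta\leq t\ell g$. Hence \eqref{U2} and \eqref{U3} become
$$\|\Psi\|_*\leq Cg,\qquad\|\Xi\|_*\leq Ct^{-1/2}(\theta+k\ell g).$$
In particular $\|\Xi\|_*$ is integrable on $(0,T)$, and $\|\Psi(s_n)\|_*\to0$ along some sequence $s_n\to0$. By \eqref{diffkey}, $\Theta(s_n)$ converges for $\|\cdot\|_*$ to a bounded function $\Theta_0$.

Let us check that $\Theta_0=0$. By \eqref{push}, $\int(\rho_0/\varrho_i)f(X_i)\,dy=\int f\,dx$ for every test function $f$. Since $X_i(s)$ tends uniformly to the identity, $\rho_0/\varrho_i(s)\rightharpoonup1$ as $s\to0$. Passing to the limit in $\rho_0/\varrho_2=e^\Theta\rho_0/\varrho_1$, we find $e^{\Theta_0}=1$.

We can therefore integrate \eqref{diffkey} from $0$:
$$\theta(t)\leq f(t)+C\int_0^ts^{-1/2}\theta\,ds,\qquad f(t)=Cg(t)+Ck\int_0^ts^{-1/2}\ell g\,ds .$$
As $k/(k-\frac12)\leq4$ and $\sqrt t\,\ell\leq1$, \eqref{hardy} gives $\|f\|_k\leq C$. By Gronwall's lemma, $\theta\leq f+C\int_0^ts^{-1/2}f\,ds$, so $\|\theta\|_k\leq C$. Returning to \eqref{U1},
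$$\|Z\|_{k+1/8}\leq C\|t\ell g+t^{1/4}\theta\|_{k+1/8}\leq CT^{1/8}\big(\|g\|_k+\|\theta\|_k\big)\leq CT^{1/8}.$$
The constant does not depend on $k$. This proves \eqref{induction} for small $T$.

Thus $\|Z\|_{L^2(0,T)}\leq T^k$ for arbitrarily large $k$, and $V=0$. It follows that $X_1=X_2$ and $u_1=u_2$, and $\rho_1=\rho_2$ by \eqref{push}. The proof of Theorem \ref{T1} is complete.\hfill$\Box$

\subsection{Proof of Corollary \ref{C1}}

Multiplication by $\rho_0$ preserves Lorentz spaces. By \eqref{lorentz} and Proposition \ref{Pomega}, $(\omega_j(m_0))$ belongs to $\ell^1$ in the first case and to $\ell^2$ in the second. In the first case $K*m_0=\sum_jH_j*m_0$ is bounded, by \eqref{K2}. Theorem \ref{T1} applies.\hfill$\Box$

\section{The proof of Theorem \ref{T2}}\label{S6}

\subsection{The case $\frac1p+\frac1{p_1}>\frac1N$}

If $p<\infty$, Proposition \ref{Pprod} shows that $\rho_0u_0\in B^{N/q-1}_{q,1}$ for some finite $q$. If $p=\infty$, then $p_1<N$ and $u_0\in L^{N,1}$ by \eqref{lorentz}. In both cases Corollary \ref{C1} gives a unique Serrin solution.

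The solutions of \cite{H1,H2} have a density bounded above and below, with $\rho-1\in C([0,T];B^{N/p}_{p,1})$, and their velocity satisfies
$$u\in C\big([0,T];B^{\frac N{p_1}-1}_{p_1,1}+B^{\frac Np+1}_{p,1}\big)\cap L^1_T\big(B^{\frac N{p_1}+1}_{p_1,1}+B^{\frac Np+1}_{p,1}\big).$$
Hence $u\in L^\infty_T(B^{-1}_{\infty,1})\cap L^1_T(B^1_{\infty,1})\subset L^2_T(L^\infty)$. By continuity of the product, $\rho u\to\rho_0u_0$ as $t\to0$. So these are Serrin solutions, and Theorem \ref{T1} shows that they are unique.

\subsection{The case $\frac1p+\frac1{p_1}\leq\frac1N$}

Decreasing $p_1$ makes the space of data smaller, so we may assume that $\frac1p+\frac1{p_1}=\frac1N$. Then $\frac N{p_1}-1=-\frac Np$.

Let $\varphi\in C_c^\infty(B(-e_1,\frac14))$ be real and nonzero. The functions $\varphi_k=\varphi(2^k\cdot)$ have disjoint supports. Split the integers $k\geq4$ into consecutive blocks $I_n$ of length $n^6$, $n\geq1$. For $\e>0$, set $\rho_0=1+a_0$, where
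\begin{align*}
a_0&=\e\sum_nn^{-2-6/p}\,\lambda_n^{-N/p}\cos(\lambda_nx_1)\sum_{k\in I_n}2^{kN/p}\varphi_k,\\
u_0&=\e\sum_nn^{-2-6/p_1}\,\lambda_n^{N/p}\cos(\lambda_nx_1)\sum_{k\in I_n}2^{kN/p_1}\varphi_k\,e_1 .
\end{align*}
For fixed $f\in C_c^\infty$ and $\lambda$ large enough, $\|f\cos(\lambda x_1)\|_{B^s_{q,1}}\leq C\lambda^s\|f\|_{L^q}$, with $C$ independent of $f$. Indeed, the blocks with $2^l$ not comparable to $\lambda$ are smaller than any power of $(2^l+\lambda)^{-1}$. The two inner sums have norms $n^{6/p}\|\varphi\|_{L^p}$ in $L^p$ and $n^{6/p_1}\|\varphi\|_{L^{p_1}}$ in $L^{p_1}$, respectively. So, if each $\lambda_n$ is large enough,
$$\|a_0\|_{B^{N/p}_{p,1}}+\|u_0\|_{B^{N/p_1-1}_{p_1,1}}\leq C\e .$$
In particular $\frac12\leq\rho_0\leq2$ for small $\e$. We also require that $\int\varphi_k^2\cos^2(\lambda_nx_1)\geq\frac14\int\varphi_k^2$ for $k\in I_n$.

By the continuity of the product noted after Proposition \ref{Pprod}, $m_0=u_0+a_0u_0$ with
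$$a_0u_0=\e^2\sum_n\sum_{k\in I_n}h_k2^k\varphi_k^2\cos^2(\lambda_nx_1)\,e_1,\qquad h_k=n^{-4-6/N}\ \text{ for }k\in I_n .$$
Since $N\geq2$,
$$\sum_kh_k^2=\sum_nn^{-2-12/N}<\infty,\qquad\sum_kh_k=\sum_nn^{2-6/N}=\infty .$$
The $k$-th term of $a_0u_0$ is bounded by $Ch_k2^k$ and is supported in a set of measure $C2^{-kN}$. So $a_0u_0\in L^{N,2}$, and $m_0$ satisfies \eqref{dini}. Moreover $K*u_0$ is bounded, as in the proof of Corollary \ref{C1}.

On the half ball $\{|x|<\frac14,\ x_1\geq0\}$, every term of the series $K*(a_0u_0)$ is nonnegative, because $x_1-y_1>0$ for $y\in\operatorname{supp}\varphi_k$. The $k$-th term is continuous, and its value at $x=0$ is at least $c\,\e^2h_k$ with $c>0$. Hence $K*(a_0u_0)$ is not essentially bounded, and neither is $K*m_0$. By Theorem \ref{T1}, there is no Serrin solution.\hfill$\Box$

\section{Appendix}

The following lemma is classical. We include a short proof, since we use it in every dimension and for a Lipschitz pressure law.

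\begin{lemma}\label{Llocal}
Let $q>N+2$, and let $\rho_0\in W^{1,q}$ and $u_0\in W^{2,q}$ be given on a torus, with $\rho_0>0$. For some $T>0$, system \eqref{NS} has a solution with $\rho>0$, $\rho\in C([0,T];W^{1,q})$ and $u\in\mathcal W:=W^{1,q}(0,T;L^q)\cap L^q_T(W^{2,q})$.
\end{lemma}

\begin{proof}
Since $\rho_0$ is positive and H\"older continuous, the $L^q$ theory of parabolic systems \cite{So} applies. The problem $\rho_0\p_tu-\A u=g$, $u(0)=u_0$, has a unique solution, and
$$\|u\|_{\mathcal W}\leq C_1\big(\|u_0\|_{W^{2,q}}+\|g\|_{L^q_T(L^q)}\big),$$
with $C_1$ independent of $T\leq1$. Let $\mathcal B$ be the set of $v\in\mathcal W$ with $v(0)=u_0$ and $\|v\|_{\mathcal W}\leq C_1(\|u_0\|_{W^{2,q}}+1)$. It is bounded in $L^\infty_T(W^{1,\infty})$, uniformly in $T$.

For $v\in\mathcal B$, let $\rho$ solve $\p_t\rho+\dv(\rho v)=0$ with $\rho(0)=\rho_0$. Then $\rho$ is bounded in $C([0,T];W^{1,q})$, and $\|\rho-\rho_0\|_{L^\infty}\to0$ as $T\to0$, uniformly in $v$. Let $u$ solve the linear problem with
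$$g=(\rho_0-\rho)\p_tv-\rho\,v\cdot\n v-\n P(\rho).$$
For small $T$ we have $\|g\|_{L^q_T(L^q)}\leq1$, so the map $v\mapsto u$ sends $\mathcal B$ into itself. It is weakly continuous, because weak convergence in $\mathcal B$ implies uniform convergence of $v$, $\n v$ and $\rho$. The Schauder--Tychonoff theorem provides a fixed point.
\end{proof}

\end{document}
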